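# Chaos in conservative Hopf-zero bifurcations without Stokes constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every nondegenerate analytic volume-preserving Hopf-zero bifurcation, each of the two heteroclinic connections of the normal form either breaks for all small parameters or extends holomorphically through the singularity. If either breaks, the flow has positive topological entropy for every small parameter. For polynomial families we give a finite algebraic certificate of breakdown, whose main condition is a congruence on the 2-jet modulo 3. It follows, with no numerical input, that the Michelson system is chaotic for every small $c>0$ and has Shilnikov homoclinic orbits for a sequence $c\to0$.

## 1. Introduction

Let $X_\mu$ be a real-analytic one-parameter family of divergence-free vector fields near $0\in\mathbb R^3$, with $X_0(0)=0$ and eigenvalues $\pm i,0$. Choose linear coordinates $x=(u,v,z)$, with $v=\bar u$ and $z$ real, in which $DX_0(0)=\operatorname{diag}(i,-i,0)$. Let $\alpha,\beta,\gamma$ be the coefficients of $z^2,uv,\mu$ in $\dot z$.

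We call $X_\mu$ an *unfolding* if $\alpha\beta>0$ and $\alpha\gamma<0$. It is *reversible* if the coordinates can be chosen so that $(u,v,z)\mapsto(v,u,-z)$ takes $X_\mu$ to $-X_\mu$.

For small $\mu>0$ there are two saddle-foci $S_\pm$. In every truncated normal form they are joined by a one-dimensional connection, the *axis*, and a two-dimensional one, the *sphere*. A connection is *intact* if it persists for $X_\mu$, and *broken* otherwise (see §2).

### Previous results

Broer and Vegter [BV] produced Shilnikov orbits by flat perturbations of smooth unfoldings. Lamb, Teixeira and Webster [LTW] treated smooth reversible unfoldings; see also [DIKS].

For analytic unfoldings, Baldomá, Castejón and Seara obtained exponentially small asymptotic formulas for the splitting of the axis [BCS1] and of the sphere [BCS2]. Each proves breakdown if a Stokes constant, which depends on the full jet of $X_0$, is nonzero. In the conservative case, Baldomá, Ibáñez and Seara [BIS] deduced Shilnikov orbits for a sequence $\mu_n\to0$, assuming that both constants are nonzero. The constant for the axis was verified for two examples with computer assistance in [BCGS], where the absence of analytic techniques for checking it is emphasized.

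The standard example is the Michelson system
$$\phi'''+\phi'+\tfrac12\phi^2=c^2,\tag{M}$$
which describes travelling waves of the Kuramoto–Sivashinsky equation. Its axis is known to break [JTM]. Computer-assisted proofs give Shilnikov orbits and cocoon bifurcations at parameters away from $0$ [W, KWZ]. I know of no earlier proof that its sphere breaks for small $c$, or that Shilnikov orbits accumulate at $c=0$.

### New results

**Theorem A (dichotomy).** *In any unfolding, each connection is either broken for all sufficiently small $\mu>0$ or intact for all sufficiently small $\mu>0$.*

1. *If the sphere is intact, the spheres lie in an invariant hypersurface $\{F(x,\mu)=0\}$, where $F$ is holomorphic near $0\in\mathbb C^4$ and $F(\cdot,0)$ has a nondegenerate critical point at $0$. For every small complex $\mu\ne0$, this surface is smooth at both equilibria and tangent there to the eigenplane of the eigenvalues near $\pm i$.*
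2. *If the axis is intact, the axes lie in an invariant graph $(u,v)=g(z,\mu)$, holomorphic near $0\in\mathbb C^2$. For every small complex $\mu\neq0$, this curve passes through both equilibria and is tangent there to the eigenline of the eigenvalue near $0$.*

For an odd prime $\ell$, let $x(s)=se_u+x_2s^2+\dots+x_{\ell-2}s^{\ell-2}$ be the unique polynomial of this form with $is\,x'(s)=X_0(x(s))+O(s^{\ell-1})$. Let $H_\ell$ be the coefficient of $s^{\ell-1}$ in the $v$-component of $X_0(x(s))$. Thus $H_3$ is simply the coefficient of $u^2$ in $\dot v$.

**Theorem B (finite certificate).** *Let $X_\mu$ be an unfolding that is polynomial in $(u,v,z,\mu)$, with coefficients in a number field $k\subset\mathbb C$. Assume:*

- **(B1)** *For some prime $\mathfrak p$ of $k$ above some $\ell\in\{3,5,7\}$, all coefficients are $\mathfrak p$-integral and $\alpha\beta\gamma H_\ell\not\equiv0 \pmod{\mathfrak p}$.*
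- **(B2)** *The characteristic polynomial of $DX_\mu$ is irreducible over $\mathbb C(\Gamma)$, where $\Gamma$ is the irreducible curve of equilibria $(x,\mu)$ through the origin.*

*Then both connections are broken for all sufficiently small $\mu>0$.*

**Theorem C (dynamics).** *Let $B_\mu$ be the ball of radius $2\sqrt\mu$ in the coordinates of §2.*

1. *Unless both connections are intact, $X_\mu$ has a compact invariant set of positive topological entropy in $B_\mu$ for every sufficiently small $\mu>0$.*
2. *A reversible unfolding has an orbit in $B_\mu$ homoclinic to an equilibrium, for a sequence $\mu\to0^+$, if and only if both connections are broken. In that case heteroclinic cycles between $S_+$ and $S_-$ occur for a sequence $\mu_n\to0$, and each $\mu_n$ is a limit of parameters with Shilnikov homoclinic orbits.*

In particular, if $X_0$ lacks an analytic centre manifold, or lacks a complex-analytic invariant cone, then every unfolding of $X_0$ is chaotic at every small $\mu>0$.

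**Theorem D (Michelson system).** *For every sufficiently small $c>0$, both connections of* (M) *are broken and* (M) *has positive topological entropy. Heteroclinic cycles and Shilnikov homoclinic orbits occur for sequences $c\to0$. Hence $U_t+U_{xxxx}+U_{xx}+UU_x=0$ has nonzero solitary waves of arbitrarily small amplitude.*

These results give breakdown, not its size. In particular, I do not prove that the Stokes constant of [BCS2] is nonzero for (M). Dissipative unfoldings are not treated.

### Method

By Theorem A, an intact connection gives invariant manifolds at complex parameters where the eigenvalues are resonant. Infinitely many resonant coefficients must then vanish. They are algebraic numbers, and we show $\ell$-adically that Galois conjugates of them are nonzero.

The link between resonances and divergence is the "parametric resurgence" known for planar saddle-nodes [RT]. The complex time domains of §3 are of the kind used in [BCS1, BCS2], and §3.3 is a Lyapunov–Schmidt reduction. Section 5 uses topological horseshoes [KY] and the symmetric cycles of [LTW].

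## 2. Normal form

Give $u,v,z$ weight $1$ and $\mu$ weight $2$. Remove the nonresonant terms of weight two, multiply the field by a suitable factor $1+\text{const}\cdot z$, and rescale. Since the divergence vanishes, we get
$$\dot u=(i-z)u+E_1,\qquad \dot v=(-i-z)v+E_2,\qquad \dot z=P+2uv+E_3,\tag{1}$$
where $P=z^2-\mu$ and the $E_j$ have weighted order at least three. This field preserves an analytic volume form.

The curve of equilibria is $u,v=O(z^3)$, $\mu=z^2+O(z^3)$. Subtracting the first two functions from $u,v$ and replacing $z$ by $\sqrt{\mu(z)}$, we make it $\{u=v=P=0\}$. Along it the normalized eigenvectors are $e_u+A(z)$, $e_v+B(z)$ and $e_z+2zC(z)$, with $A,B=O(z^2)$ and $C=O(z)$. The substitution $x\mapsto x+uA+vB+PC$ makes $DX$ **diagonal at every equilibrium**.

These changes keep the form (1), and all the steps respect reversibility. With $n=|u|+|v|+|z|+|\mu|^{1/2}$ we now have
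$$E_1,E_2=O\big(n^2(|u|+|v|)+n|P|\big),\qquad E_3=O\big(n(|u|^2+|v|^2+|P|)\big).\tag{2}$$

Put $\mu=\delta^2$ and $S_\pm=(0,0,\pm\delta)$. Scaling space by $\delta$ and time by $1/\delta$ gives
$$\dot u=(i/\delta-z)u+O(\delta),\qquad \dot z=z^2-1+2|u|^2+O(\delta).\tag{3}$$
Pass to a rotating frame. The time-$2\pi\delta\lceil1/\delta\rceil$ map then converges, in every $C^k$ norm, to the time-$2\pi$ map of $\dot u=-zu$, $\dot z=z^2-1+2|u|^2$. So compact pieces of the invariant manifolds of $S_\pm$ converge in $C^k$ to the $z$-axis and the unit sphere.

Identify $\Sigma=\{z=0\}$ with $\mathbb C$. Let $a_\pm$ be the first intersection with $\Sigma$ of the inner branch of the one-dimensional manifold of $S_\pm$. Let
$$C_\pm=\{|u|^2=1+\psi_\pm(\arg u)\}$$
be the first intersection of its two-dimensional manifold. The axis is *intact* if $a_+=a_-$. The sphere is *intact* if $C_+=C_-$.

## 3. Proof of Theorem A

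We use the unscaled system (1), with $u,v,z$ independent complex variables.

### 3.1. An intact connection extends to a fixed complex neighbourhood

**Lemma 1.** *There are $C,r_0>0$ such that the following hold for $r\le r_0$ and $0<\delta\le r^2$.*

*(a) If the sphere is intact, there is a holomorphic function $F$ on $|u|,|v|,|z|<5r$ such that $F$ divides $XF$, $F(S_\pm)=0$, and $|F-uv-z^2|\le Cr^3$.*

*(b) If the axis is intact, there is an invariant holomorphic graph $(u,v)=g(z)$ over $|z|<5r$, through $S_\pm$, with $|g|\le Cr^2$.*

*Proof.* Let $\rho_0(t)=\delta/\cosh\delta t$, and let $d(t)$ be the distance from $t$ to the set of poles $t_*$ of $\rho_0$. For a large fixed $R$, put
$$U=\{t:\ \operatorname{Re}t<\min_{t_*}|\operatorname{Im}(t-t_*)|-R\}.$$
Then $U\cup(-U)$ is the complement of the diamonds $|\operatorname{Re}(t-t_*)|+|\operatorname{Im}(t-t_*)|\le R$. The components of $U\cap(-U)$ are diamonds centred at the points of $i\pi\mathbb Z/\delta$.

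In the regions used below,
$$n\asymp\delta+1/d(t)=O(1/R),\qquad |\rho_0|\asymp n\,e^{\delta\operatorname{Re}t}.$$
A path $t(\sigma)$ that starts in $U$ and satisfies $|dt/d\sigma+1|\le1/10$ stays in $U$. It also satisfies $d(t(\sigma))\ge \text{const}\cdot(d(t(0))+\sigma)$, because $U$ avoids the sectors $|\arg(t-t_*)|\le\pi/4$. Hence, for integers $j,k\ge1$,
$$\int_0^\infty n^j|\rho_0|^k\,d\sigma\le C\,n^{j-1}|\rho_0|^k\big|_{\sigma=0}.\tag{4}$$

**(a)** Introduce coordinates $(t,\eta,\theta)$ by
$$u=\rho e^{i\theta},\quad v=\rho e^{-i\theta},\quad z=\delta\tanh\delta t,\quad \rho^2(\rho^2+P)=\rho_0^4\,\eta,$$
with $\rho/\rho_0$ near $1$. Note that $P=-\rho_0^2$. Consider the region $t\in U/(2\pi i\mathbb Z/\delta)$, $|\eta|<\eta_0$, $\theta\in\mathbb R$, with $\eta_0$ small.

By (2), $\dot\theta=1+O(n^2)$ there. Using $\theta$ as time, we find
$$\frac{dt}{d\theta}=1+O(|\eta|+n),\qquad \frac{d(\rho_0^4\eta)}{d\theta}=O(n^2|\rho_0|^4).$$
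Let $W$ be the set of points whose whole backward orbit stays in the region. By (4), $|\eta|\le Cn\le\eta_0/2$ on $W$ if $R$ is large. In particular, $W$ is closed in the region.

Let $z=\varphi_\pm(u,v)$ be the local complex two-dimensional manifolds of $S_\pm$. The invariance equation gives
$$\varphi_-=-\delta+\rho^2(1+O(\delta))/(2\delta)+O_\delta(\rho^3).$$
So for very negative $\operatorname{Re}t$, this manifold is a single graph $\eta(t,\theta)$ contained in $W$. There are no other points of $W$ there, since $|z-\varphi_-|$ grows exponentially in backward time unless it is zero.

Every backward orbit in $W$ reaches this neighbourhood of $S_-$. So for fixed $\theta$ the slice of $W$ is a smooth complex curve. Its projection to $t$ is proper, and has degree one near $\operatorname{Re}t=-\infty$. The slice is therefore a holomorphic graph $\eta^{\rm u}(t,\theta)=O(n)$ over all of $U$. For real $t$ it is real, by uniqueness, and describes the real unstable manifold. In the same way, the stable manifold of $S_+$ is a graph $\eta^{\rm s}$ over $-U$.

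If the sphere is intact, then $\eta^{\rm u}=\eta^{\rm s}$ for real $t$ near $0$. By the identity theorem and the symmetry $(\rho,\theta)\mapsto(-\rho,\theta+\pi)$, they agree on $U\cap(-U)$. For each real $\theta$ we thus obtain a holomorphic function
$$\rho(t)=\rho_0(t)(1+O(n))$$
on the Riemann sphere with coordinate $e^{\delta t}$, minus two diamonds.

By Rouché's theorem, $\rho(t)$ takes each value $\rho$ with $|\rho|\le1/(6R)$ exactly twice. Let $z_1,z_2$ be the corresponding values of $z$. Then $z_1+z_2$ and $z_1z_2$ are holomorphic in $\rho$.

Where $|t-t_*|\asymp1/r$, we have $z=(t-t_*)^{-1}(1+O(r))$ and $\rho(t)=\mp i(t-t_*)^{-1}(1+O(r))$, with opposite signs at the two poles. So for $|\rho|=10r$ there is one solution near each pole, and $z_{1,2}=\pm i\rho(1+O(r))$. Thus
$$z_1+z_2=O(r^2),\qquad z_1z_2-\rho^2=O(r^3)\qquad(|\rho|\le10r).$$

Near $\rho=0$, the functions $z_1+z_2$ and $z_1z_2$ are the germs $A=\varphi_++\varphi_-$ and $B=\varphi_+\varphi_-$. Cauchy's estimate in $\rho$, followed by taking Fourier coefficients in $\theta$, bounds their Taylor coefficients in $(u,v)$. It shows that they converge on $|u|,|v|\le5r$, with $A=O(r^2)$ and $B-uv=O(r^3)$.

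Put $F=z^2-Az+B$. The Weierstrass remainder of $XF$ modulo $F$ vanishes near $u=v=0$, hence everywhere.

**(b)** Put $z=-\delta\tanh\delta t$, and use real time in the region $t\in U$, $|u|+|v|<L|\rho_0|^2$. If $R$ is large in terms of $L$, then (2) gives
$$\dot t=1+O(n),\qquad (\rho_0u)^{\boldsymbol\cdot}=i\rho_0u+O(n|\rho_0|^3),$$
and similarly for $v$, with constants independent of $L$. By (4), backward orbits that stay in the region satisfy $|u|+|v|\le C|\rho_0|^2$. Take $L=2C$.

As in (a), these orbits form a closed complex curve, proper over $U$. Near $\operatorname{Re}t=-\infty$ it is the local unstable curve of $S_+$, so it is a graph. If the axis is intact, it glues to the stable graph of $S_-$ over $-U$. The result is a graph $g(z)=O(|P|)$ over a fixed $z$-disc. ∎

### 3.2. A left inverse with no loss of derivative

Let $D=\{0\}\cup\{z:|\operatorname{Re}z^{-1}|+|\operatorname{Im}z^{-1}|>1\}$. This star-shaped domain lies between the discs of radii $1$ and $\sqrt2$.

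**Lemma 2.** *For real $\omega$ with $|\omega|\ge1$, the operator $f\mapsto i\omega f-z^2f'$ has a left inverse $G_\omega$ defined on $H^\infty(D)$, with*
$$|\omega|\,\|G_\omega g\|_\infty+\|(G_\omega g)'\|_\infty\le C\|g\|_\infty,$$
*where $C$ is independent of $\omega$.*

*Proof.* We may take $\omega>0$. In the variable $t=1/z$ the operator is $\partial_t+i\omega$, on the exterior of the unit diamond. Put
$$J(g)=\oint e^{i\omega(s+i)}g(s)\,ds.$$
Shrinking the contour to the diamond gives $|J(g)|\le C\|g\|/\omega$. The function $g_\omega=1/(\omega(t+i)-i)$ has norm at most $\sqrt2$, and $J(g_\omega)=2\pi i/(e\omega)$. So $\tilde g=g-J(g)g_\omega/J(g_\omega)$ satisfies $\|\tilde g\|\le C\|g\|$ and $J(\tilde g)=0$.

Therefore
$$G_\omega g(t)=\int_{i\infty}^te^{i\omega(s-t)}\tilde g(s)\,ds$$
is single-valued. Every $t$ can be reached by a path that descends within $45^\circ$ of the vertical, so $\|G_\omega g\|\le C\|g\|/\omega$. In particular, $G_\omega g$ is holomorphic at $z=0$. Its $z$-derivative is bounded by the differential equation away from $0$, and by Cauchy's estimate near $0$.

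If $g=(\partial_t+i\omega)f$ with $f\in H^\infty(D)$, then $J(g)=0$. So $G_\omega g-f$ is a bounded multiple of $e^{-i\omega t}$, hence zero. ∎

### 3.3. Conclusion

Scale $x$ by $r$, $\mu$ by $r^2$ and time by $1/r$. On any fixed polydisc,
$$X=\tfrac ir(u\partial_u-v\partial_v)+Y+O(r+|\mu|),\qquad Y=-z(u\partial_u+v\partial_v)+(z^2+2uv)\partial_z.$$

**The sphere.** We use three spaces:

- $\mathcal A$ is the Banach algebra of series $\sum a_{jk}(z)u^jv^k$ with norm $\sum2^{j+k}\|a_{jk}\|_{H^\infty(D)}$.
- $\mathcal A_0\subset\mathcal A$ consists of the series with no monomial divisible by $uv$.
- $\mathcal B=\{f\in\mathcal A_0:\partial_uf,\partial_vf,\partial_zf\in\mathcal A\}$, with its natural norm.

For $\|f\|_{\mathcal B}<1$ put $F=uv+z^2+f$. Since $\|z^2+f\|<3<\|uv\|$, a Neumann series writes each $g\in\mathcal A$ uniquely as $g=KF+\operatorname{Rem}_fg$, with $K\in\mathcal A$ and $\operatorname{Rem}_fg\in\mathcal A_0$. The operator $\operatorname{Rem}_f$ is bounded and holomorphic in $f$.

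Invariance of $\{F=0\}$ is expressed by
$$\mathcal N(f,\mu):=\operatorname{Rem}_f(XF)=0.$$
The rotation preserves $\mathcal A_0$, and $Y(uv+z^2)=2z(uv+z^2)$. Hence, as holomorphic maps from the unit ball of $\mathcal B$ to $\mathcal A_0$,
$$\mathcal N(f,\mu)=\mathcal Lf+O(\|f\|_{\mathcal B}^2+r+|\mu|).$$
Here $\mathcal L$ acts on the coefficient $f_k(z)$ of $u^k$ (for $k\ge0$) or of $v^{-k}$ (for $k<0$) by
$$f_k\mapsto (ik/r)f_k-z^2f_k'-(|k|+2)zf_k.$$

For $k=0$, a bounded left inverse is $g\mapsto-z^{-2}\int_0^z(g-g(0))$. For $k\ne0$, use Lemma 2 and a Neumann series, since $(|k|+2)zG_{k/r}$ has norm $O(r)$. We obtain a left inverse $G:\mathcal A_0\to\mathcal B$ of $\mathcal L$, bounded uniformly for small $r$.

So for small $r$ and $|\mu|$, the map $f\mapsto f-G\mathcal N(f,\mu)$ is a contraction of a ball of small radius $\epsilon_0$ independent of $r$. Its fixed point $f(\mu)$ is holomorphic in a full disc about $\mu=0$. It is the only possible zero of $\mathcal N(\cdot,\mu)$ in the ball.

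Suppose that the sphere is intact along a sequence $\mu_j\to0^+$. After scaling, Lemma 1 gives $F_j=uv+z^2+O(r)$ on the polydisc of radius $5$. Divide $uv$ by $F_j$ in the algebra analogous to $\mathcal A$, with weights $3^{j+k}$ and domain $|z|<2$. This yields a unit $K_j=1+O(r)$ with $K_jF_j=uv+z^2+f_j$ and $\|f_j\|_{\mathcal B}=O(r)$.

Fix $r$ so small that $\|f_j\|_{\mathcal B}<\epsilon_0$. Then $f_j=f(\mu_j)$, and by the identity theorem $\mathcal N(f(\mu),\mu)\equiv0$. Likewise, $F=uv+z^2+f(\mu)$ vanishes at $S_\pm$ for all small complex $\mu$.

By Rouché's theorem, these are the only two zeros of $F(0,0,\cdot)$ in the unit disc, and they are simple for $\mu\ne0$. So the surface is smooth at $S_\pm$. Its tangent plane is $DX$-invariant and transverse to $e_z$, hence is the $(u,v)$-plane. Letting $\mu\to0$ gives $d_xF(0,0)=0$. The Hessian is nondegenerate because $\epsilon_0$ is small.

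For real $\mu>0$, uniqueness of the stable and unstable manifolds shows that $F$ vanishes on $C_+$ and $C_-$. But $\rho\mapsto F(\rho e^{i\theta},\rho e^{-i\theta},0)$ has only two zeros in the unit disc. Hence $C_+=C_-$ for all small $\mu>0$.

**The axis.** The invariance equation is $(X^u,X^v)=g'X^z$ on the graph of $g$, where $g,g'\in H^\infty(D)^2$. Up to $O(\|g\|^2+\|g'\|^2+r+|\mu|)$, it is given by the operators $\pm i/r-z^2\partial_z-z$.

Lemma 2, the same contraction and Lemma 1(b) give a holomorphic invariant graph $g(z,\mu)$ through $S_\pm$, as soon as the axis is intact along a sequence $\mu_j\to0^+$. Its tangent at $S_\pm$ is an eigenline transverse to the $(u,v)$-plane, so it is spanned by $e_z$. For $\mu>0$ the graph therefore contains both one-dimensional manifolds, and $a_+=a_-$. ∎

## 4. Proof of Theorem B

Return to the polynomial coordinates. Adjoin $i$ to $k$ and replace $X$ by $-iX$, so that the linear part is $\Lambda=\operatorname{diag}(1,-1,0)$. Keep the names $\alpha,\beta,\gamma$ for the new coefficients.

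Use $\mathfrak p$ to embed $k$ in $\mathbb C_\ell$, which has valuation ring $\mathcal O$ and maximal ideal $\mathfrak m$. Let $c_1,c_2,c_3$ be the coefficients of $uz$ in $\dot u$, of $vz$ in $\dot v$, and of $v^2$ in $\dot u$. Zero divergence gives
$$c_1+c_2=-2\alpha.\tag{5}$$

### 4.1. An $\ell$-adic majorant

Solve $s\,x'(s)=X_0(x(s))$ formally, with $x=\sum_{j\ge1}x_js^j$ and $x_1=e_u$:
$$(j-\Lambda)x_j=N_j:=\sum_{d\ge2}\ \sum_{j_1+\dots+j_d=j}B_d(x_{j_1},\dots,x_{j_d}).$$
The $B_d$ are multilinear with coefficients in $\mathcal O$. Put
$$w_j=\tfrac12(j-1)!\,j!\,(j+1)!,\qquad b_j=w_jx_j,\qquad Q_j=j(j^2-1)(j-\Lambda)^{-1}.$$
The matrix $Q_j$ is integral, and
$$b_j=Q_j\,w_{j-1}N_j,\qquad w_{j-1}N_j=\sum\frac{w_{j-1}}{w_{j_1}\cdots w_{j_d}}B_d(b_{j_1},\dots,b_{j_d}).\tag{6}$$
By Legendre's formula, the fraction has valuation $\sum_{q=\ell,\ell^2,\dots}\Delta_q$, where
$$\Delta_q=f_q(j-1)-\sum_if_q(j_i),\qquad f_q(j)=\Big\lfloor\frac{j-1}q\Big\rfloor+\Big\lfloor\frac jq\Big\rfloor+\Big\lfloor\frac{j+1}q\Big\rfloor.$$

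**Lemma 3.** *Always $\Delta_q\ge0$. Let $r_i\in[1,q]$ be the residue of $j_i$ modulo $q$. Then $\Delta_q=0$ exactly in the following cases:*

- *$\sum r_i\le q-1$;*
- *$d=2$ and the residues are $\{1,q-1\}$, $\{1,q\}$, $\{q-1,q\}$ or $\{q,q\}$;*
- *$q=3$, $d=2$ and the residues are $\{2,2\}$.*

*Proof.* Suppose $A$ of the residues equal $q-1$, $B$ of them equal $q$, and the others sum to $S$. Since $f_q(j+q)=f_q(j)+3$,
$$\Delta_q=2A+B+f_q(S-A-1).$$
If $A=B=0$, this is nonnegative, and it vanishes exactly when $S\le q-1$.

Otherwise it is positive unless $S-A-1\le0$. For $j\le0$ we have $f_q(j)\ge j-1$, so in that case $\Delta_q\ge A+B+S-2\ge d-2$. Vanishing forces $d=2$ and all residues in $\{1,q-1,q\}$. Checking these pairs gives the list. ∎

By induction, all $b_j$ and $w_{j-1}N_j$ are integral. For $m=\ell^M$ with $M\ge1$, put
$$h_m=w_{m-2}N_{m-1}^v\in\mathcal O.$$

### 4.2. The majorant is attained at every scale

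**Proposition 4.** *Every $h_m$ is a unit.*

*Proof.* For $m=\ell$ this is (B1). Assume that $h=h_m$ is a unit. We show that $h_{\ell m}$ is a unit.

Put $\varpi=m^3w_{m-2}$, $T=s^m/\varpi$ and $\mathsf D=T\,d/dT$. Legendre's formula gives $|w_{j+m}|=|\varpi w_j|$ for $j\ge1$ with $j+m\le\ell m-2$. Grouping indices modulo $m$, we can therefore write
$$\sum_{j\le\ell m-2}x_js^j=\sum_{r=1}^{m-2}\frac{s^r}{w_r}\mathbf Y_r(T)+\frac{m^2}s\mathbf V(T)+m\mathbf Z(T).$$
Here $\mathbf Y_r,\mathbf V,\mathbf Z\in\mathcal O[T]^3$ have degree less than $\ell$, and $\mathbf V(0)=\mathbf Z(0)=0$.

Group $\sum_{j\le\ell m-1}N_js^j$ in the same way:
$$ms\,\mathbf n_1+\sum_{r=2}^{m-2}\frac{s^r}{w_{r-1}}\mathbf n_r+\frac{m^3}s\mathbf n_{m-1}+m^2\mathbf n_m.$$
The coefficients of the polynomials $\mathbf n_r(T)$ are units times the corresponding $w_{j-1}N_j$. So they are integral, and modulo $\mathfrak m$ only the products listed in Lemma 3 for $q=m$ contribute to them. The $T^\ell$ coefficient $h'$ of $\mathbf n^v_{m-1}$ is a unit times $h_{\ell m}$.

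Modulo $T^\ell$, the equations are
$$(1+m\mathsf D-\Lambda)\mathbf Y_1=m\mathbf n_1,\qquad (m\mathsf D-1-\Lambda)\mathbf V=m\mathbf n_{m-1},\qquad(m\mathsf D-\Lambda)\mathbf Z=m\mathbf n_m,$$
$$(r+m\mathsf D-\Lambda)\mathbf Y_r=r(r^2-1)\mathbf n_r\qquad(2\le r\le m-2).$$

From now on we reduce modulo $\mathfrak m$. The first line gives $\mathbf Y_1=ye_u$, $\mathbf V=Ve_v$ and $\mathbf Z=Ze_z$, for scalar polynomials $y,V,Z$ with $y(0)=1$.

For $2\le r\le m-2$, none of $r-1,r,r+1$ is divisible by $m$. So $r(r^2-1)(r+m\mathsf D-\Lambda)^{-1}$ reduces to $Q_r$. Only the first case of Lemma 3 contributes to these classes, and the recursion is the same as (6). Hence $\mathbf Y_r=b_ry^r$ modulo $T^\ell$.

The remaining equations, with the factor $m$ cancelled before reduction, are
$$\mathsf Dy=c_1yZ+c_3'V^2/T,\qquad \mathsf DZ=\alpha Z^2+\beta yV\pmod{T^\ell},$$
$$\mathsf DV=c_2VZ+hTy^{m-1}-h'T^\ell\pmod{T^{\ell+1}}.$$
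Here $c_3'=c_3$ if $m=3$, and $c_3'=0$ otherwise.

Put $I=yV$. In characteristic $\ell$ we have $y^m\equiv1\pmod{T^\ell}$, so (5) gives
$$\mathsf DI=-2\alpha IZ+hT+c_3'V^3/T-h'T^\ell\pmod{T^{\ell+1}}.$$
The $T^\ell$ coefficient of any $\mathsf D$-derivative vanishes. When $\ell=3$, so does that of $V^3/T$. Also $\beta IZ=\frac12\mathsf D(Z^2)-\alpha Z^3$ modulo $T^{\ell+1}$. Comparing $T^\ell$ coefficients gives
$$\beta h'=2\alpha^2\,[T^\ell]Z^3.$$

For $\ell=3$ we have $[T^3]Z^3=(\beta h)^3\ne0$.

For $\ell=5,7$, eliminating $I$ gives $\mathsf D^2Z=2\alpha^2Z^3+\beta hT$ modulo $T^\ell$. So $\alpha Z$ is the truncation below degree $\ell$ of $\tau+\frac29\tau^3+\frac4{75}\tau^5$, where $\tau=\alpha\beta hT$. The coefficient of $\tau^\ell$ in its cube is $2/3$ for $\ell=5$ and $208/675$ for $\ell=7$. Each is nonzero modulo $\ell$. ∎

### 4.3. Resonant equilibria without invariant manifolds

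**Proposition 5.** *Let $m=\ell^M$ and $0<p<m$ with $\ell\nmid p$. Over $\mathbb C_\ell$, the branch of $\Gamma$ at the origin contains an equilibrium $x_*$ whose eigenvalues $(\lambda_1,\lambda_2,\lambda_3)\equiv(1,0,-1)\pmod{\mathfrak m}$ are proportional to $(p,-m,m-p)$. At this point:*

*(a) there is no smooth formal invariant surface tangent to the eigenplane of $\lambda_1,\lambda_2$;*

*(b) if $p=1$, there is no smooth formal invariant curve tangent to the eigenline of $\lambda_1$.*

*Proof.* By (B1) and Hensel's lemma, the branch is given by $u,v,\mu\in z^2\mathcal O[[z]]$, and the eigenvalues lie in $\mathcal O[[z]]$. We have $-\lambda_2/\lambda_1=-2\alpha z+O(z^2)$. This series takes the value $m/p$ at a point $z_*$ with $|z_*|=|m|$. Fix this equilibrium and its parameter. Then
$$\lambda_2\equiv2\alpha z_*\equiv-m/p\pmod{m^2}.$$

*Step 1: expansion along an invariant curve.* Put $z=z_*(1-2\zeta)$ and $\mathcal R=\mathcal O[[\zeta]]$. There is an invariant curve $\hat x_0=(\varphi,\psi,z)$ through $x_*$ with $\varphi,\psi\in m^2\mathcal R$. Indeed, let $\partial=X^z(\hat x_0)\,d/dz$, which maps $\mathcal R$ into $m\mathcal R$. The invariance equations
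$$\varphi=\partial\varphi-(X^u-u)(\hat x_0),\qquad\psi=-\partial\psi+(X^v+v)(\hat x_0)$$
define a contraction on such curves. Along the solution,
$$\partial=\lambda_2\,\varepsilon(\zeta)\,\zeta\frac d{d\zeta},\qquad\varepsilon\equiv1-\zeta\pmod{m\zeta\mathcal R}.$$

Let $A=DX(\hat x_0)$, so that $A\equiv\Lambda\pmod m$. Another contraction gives $\hat x_1\equiv e_u\pmod m$, with $u$-component $1$, and $\lambda\in\mathcal R$ such that
$$(\lambda+\partial-A)\hat x_1=0,\qquad\lambda\equiv1+c_1z\pmod{m^2},\qquad \lambda(0)=\lambda_1.$$

Now solve $(\lambda s\partial_s+\partial)\hat x=X(\hat x)$ through order $m-2$ in $s$, with $\hat x=\sum_{j=0}^{m-2}\hat x_j(\zeta)s^j$. For $j\ge2$ the equation is
$$(j\lambda+\partial-A)\hat x_j=\hat N_j.$$
Here $\hat N_j$ is formed like $N_j$, from the Taylor coefficients of $X$ at $\hat x_0$. These are congruent modulo $m$ to those of $X_0$ at the origin.

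The operator on the left is congruent to $j-\Lambda$ modulo $m$, and $m(j-\Lambda)^{-1}\equiv0\pmod\ell$ for $2\le j\le m-2$. So it is invertible, and $j(j^2-1)$ times its inverse is congruent to $Q_j$ modulo $\ell$. By (6) and Lemma 3, $w_j\hat x_j\equiv b_j$ for $1\le j\le m-2$, and
$$w_{m-2}\hat N_{m-1}\equiv w_{m-2}N_{m-1}\pmod{\ell\mathcal R}.$$

Let $\xi(\zeta)$ be the covector with $v$-component $1$ that annihilates $d\hat x_0/dz$ and $\hat x_1$. Then $\xi\equiv(0,1,0)\pmod m$. Hence
$$w_{m-2}\,\xi\cdot\hat N_{m-1}\equiv h_m\pmod{\ell\mathcal R},\qquad \nu:=\xi\cdot Ae_v\equiv-1+c_2z\pmod{m^2}.\tag{7}$$

*Step 2: proof of (b).* Such a curve has a parametrization in which the flow is $\lambda_1s\partial_s$ and the first coefficient is $\hat x_1(0)$. Its coefficients through order $m-2$ are then the $\hat x_j(0)$. Since $(m-1)\lambda_1=\lambda_3$, the equation at order $m-1$ requires $\xi(0)\cdot\hat N_{m-1}(0)=0$. This contradicts (7) and Proposition 4.

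*Step 3: a linear equation in case (a).* Suppose $\{\Phi=0\}$ is such a surface. Then $X\Phi=K\Phi$ with $K(x_*)=\lambda_3$. Write $\Phi(\hat x)=\sum\Psi_j(\zeta)s^j$.

If $j\le m-2$ and all earlier $\Psi_i$ vanish, then $(j\lambda+\partial-K(\hat x_0))\Psi_j=0$. A leading term $\zeta^e$ in $\Psi_j$ would give $j\lambda_1+e\lambda_2=\lambda_3$, that is, $(j+1)p=(e+1)m$. This is impossible, so $\Psi_0=\dots=\Psi_{m-2}=0$.

In particular, $d\Phi(\hat x_0)$ is a multiple of $\xi$. After multiplying $\Phi$ by a unit depending only on $z$, it equals $\xi$. Differentiating $X\Phi=K\Phi$ in $v$ then gives $K(\hat x_0)=\nu$. So $g=\Psi_{m-1}\in\mathbb C_\ell[[\zeta]]$ satisfies
$$(\partial+(m-1)\lambda-\nu)g=-\xi\cdot\hat N_{m-1}.$$

*Step 4: this equation has no solution.* By (5) and (7),
$$(m-1)\lambda-\nu\equiv m+2\alpha z\equiv\lambda_2(1-p-2\zeta)\pmod{m^2}.$$
At $\zeta=0$ the left side equals $\lambda_2(1-p)$ exactly. Dividing the equation by $\lambda_2\varepsilon$ gives
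$$\zeta g'+\Big(1-p-\frac{(p+1)\zeta}{1-\zeta}+\sum_{i\ge1}e_i\zeta^i\Big)g=-\frac{\xi\cdot\hat N_{m-1}}{\lambda_2\varepsilon},\qquad e_i\in m\mathcal O.$$

Since $p<m$ and $\ell$ is odd, $\Xi=\exp\sum_{1\le i<p}e_i\zeta^i/i$ lies in $1+\ell\mathcal R$. Put $\tilde g=-\lambda_2w_{m-2}(1-\zeta)^{p+1}\Xi g$. By (7),
$$\zeta\tilde g'+(1-p)\tilde g\in h_m(1-\zeta)^p+\ell\mathcal R+\zeta^p\mathbb C_\ell[[\zeta]].$$
The coefficient of $\zeta^{p-1}$ is zero on the left. On the right it is congruent to $\pm ph_m$, a unit. This is a contradiction. ∎

### 4.4. From $\mathbb C_\ell$ to $\mathbb C$

The next lemma is of a type familiar from work of Sprindžuk and Dèbes [D]. We use the Siegel–Mahler theorem [S]: on a smooth projective geometrically irreducible curve over a number field, a nonconstant function that is $S$-integral at infinitely many rational points has at most two geometric poles.

**Lemma 6.** *Let $\mathcal C$ be a geometrically irreducible curve over $k$, and let $\vartheta\in k(\mathcal C)$ have a simple zero. For all but finitely many $t\in2^{\mathbb Z}\ell^{\mathbb Z}$, the fibre $\vartheta^{-1}(t)$ is a single $\operatorname{Gal}(\bar k/k)$-orbit.*

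*Proof.* Let $G$ be the Galois group of the Galois closure of $k(\mathcal C)/k(\vartheta)$. It acts transitively on the generic fibre. If the claim fails, one intransitive subgroup $H$ is a decomposition group for infinitely many such $t$.

The curve defined by the fixed field of $H$ then has infinitely many rational points at which $\vartheta+1/\vartheta$ is integral away from $2\ell$. By Siegel–Mahler, $\vartheta$ has only one geometric zero on that curve. So an inertia group $I$ over $0$ is transitive on $G/H$, which means $G=HI$.

Because $\vartheta$ has a simple zero on $\mathcal C$, the group $I$ fixes a point $e$ of the generic fibre. Then $He=Ge$, so $H$ is transitive, a contradiction. ∎

*Proof of Theorem B.* Consider the curve of points of $\Gamma$ together with an ordering $(\lambda_1,\lambda_2,\lambda_3)$ of the eigenvalues. Let $\mathcal C$ be its component through the smooth rational point $o=(0;1,0,-1)$. It is defined over $k$ and contains the points of Proposition 5. The function $\vartheta=-\lambda_2/\lambda_1$ has a simple zero at $o$.

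By (B2), the Galois group of the characteristic polynomial over $\mathbb C(\Gamma)$ contains the 3-cycles. So $\mathcal C$ also contains $o'=(0;-1,1,0)$, where $\vartheta=1$, and $o''=(0;0,-1,1)$, where $\vartheta=\infty$.

Suppose the sphere is intact. As $\log\ell/\log2$ is irrational, there are infinitely many $t=\ell^M/2^b>1$, with $M,b\ge1$, tending to $1$. For such $t$ close to $1$, there is a complex point of $\vartheta^{-1}(t)$ near $o'$. By Theorem A it has a smooth invariant surface tangent to the eigenplane of $\lambda_1,\lambda_2$.

By Lemma 6, for all but finitely many of these $t$, some field isomorphism $\mathbb C\to\mathbb C_\ell$ extending our embedding of $k$ sends this point to the point of Proposition 5 with $p=2^b$. It carries the Taylor series of the surface to a formal invariant surface. This contradicts Proposition 5(a).

If the axis is intact, take $t=\ell^M$ and complex points near $o''$. The same argument contradicts Proposition 5(b). By Theorem A, both connections are broken for all small $\mu>0$. ∎

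## 5. Proof of Theorem C

We use the real scaled system (3). Near the unit circle of $\Sigma$, put $\theta=\arg u$ and
$$h_\pm=1+\psi_\pm(\theta)-|u|^2,\qquad M(\theta)=h_+-h_-.$$
The disc bounded by $C_\pm$ and an invariant cap together bound a solid region. So the flux of the invariant volume through each of these discs is zero. Since $\dot z>0$ near the unit circle, **$M$ either vanishes identically or takes both signs.**

### 5.1. Passage near a saddle-focus

Let $T_-$ be the next intersection with $\Sigma$ under the forward flow, for points $w\ne a_-$ near $a_-$. Define $T_+$ in the same way near $a_+$, using the backward flow.

**Lemma 7.** *For small $\delta$, the map $T_\pm$ is a diffeomorphism from a punctured disc of fixed radius about $a_\pm$ onto a set containing a fixed collar $\{0<h_\pm<h_0\}$. With $\varrho=|w-a_\pm|$,*
$$h_\pm(T_\pm w)=\varrho^2(1+o(1)),$$
$$\arg T_\pm w=\arg(w-a_\pm)\mp k_\pm(\delta)\big(\log(1/\varrho)+c_0+o(1)\big).$$
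*Here $c_0$ is a constant and $\delta k_\pm\to1$. The errors are continuous in $(w,\delta)$ and tend to zero uniformly as $(\varrho,\delta)\to0$.*

*Proof.* We treat $T_-$. On a bounded part of $\{z\le0\}$, write the stable curve of $S_-$ as $u=\sigma(z)$ and its unstable surface as $|x|^2=1+\psi(x/|x|)$, where $|x|^2=|u|^2+z^2$. By §2, $\sigma,\psi\to0$ in every $C^k$ norm. Invariance of the surface also gives $\delta^{-1}\partial_\theta\psi\to0$.

Put
$$\xi=u-\sigma(z),\qquad\Phi=1-|x|^2+\chi(|x|)\psi(x/|x|),$$
where the cutoff $\chi$ vanishes near $0$ and equals $1$ on $[1/2,\infty)$. The zero sets of $\xi$ and $\Phi$ are invariant. By Hadamard's lemma,
$$\dot\xi=(i/\delta-z+e_1)\xi+e_2\bar\xi,\qquad\dot\Phi=(2z+e_3)\Phi,$$
with $e_j\to0$ in $C^1$.

At $S_-$ the linear part is diagonal. By volume preservation its eigenvalues are $\lambda,\bar\lambda,-2\operatorname{Re}\lambda$, and $\lambda=i/\delta+1+o(1)$. Writing $d$ for the distance to $S_-$, we get
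$$(\log\xi)^{\boldsymbol\cdot}=\lambda-(1+z)+o(1)\,d,\qquad(\log\Phi)^{\boldsymbol\cdot}=-2\operatorname{Re}\lambda+2(1+z)+o(1)\,d.$$

Outside a fixed small neighbourhood of $S_-$, the orbit follows the axis and then the sphere, modulo rotation, for a bounded time. Inside it, $d\le C(|\xi|+\Phi)$, while $|\xi|$ grows and $\Phi$ decays exponentially. So $\int d\,dt$ is bounded, and $\int(1+z)\,dt$ converges to the sum $c_0$ of the integrals along the two limiting half-orbits.

At entry, $\xi=w-a_-$ and $\Phi=1+o(1)$. At exit, $\xi=T_-w+o(1)$ has modulus $1+o(1)$, and $\Phi=h_-$. Integration gives both formulas, with $k_-=\operatorname{Im}\lambda/\operatorname{Re}\lambda$. Following orbits backward from the collar proves the statement about the image. ∎

### 5.2. Positive entropy

We construct a return map $T$ and disjoint compact sets $Q_0,Q_1$, each with two marked sides. A *crossing* of $Q_j$ is a path in $Q_j$ joining its marked sides. We verify:

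$(*)$ For $i,j\in\{0,1\}$, every crossing of $Q_i$ has a subpath that $T$ maps to a crossing of $Q_j$.

In both cases below, the set of points of $Q_0\cup Q_1$ mapped into $Q_0\cup Q_1$ is compact, and $T$ is continuous and injective on it. By $(*)$, every finite itinerary occurs. So a compact invariant set factors onto the full 2-shift. Return times on this set are bounded, and the flow has positive entropy.

**Case 1: the axis is broken.** Let $T=T_+^{-1}T_-$. Use an affine complex coordinate $w$ on $\Sigma$ with $a_-=0$ and $a_+=1$. Put
$$Q_j=\{\tfrac34\le|w|\le\tfrac54,\ (-1)^j\operatorname{Im}w\ge\tfrac14\},$$
with the two circular sides marked.

Along a crossing, put $l_-=\log|w|$ and, where $T$ is defined, $l_+=\log|Tw-1|$. Since $\arg w$ is bounded on $Q_j$, Lemma 7 gives, for bounded changes in $l_\pm$,
$$\Delta\arg(Tw-1)=-\delta^{-1}\big(\Delta l_-+\Delta l_++o(1)\big).\tag{8}$$

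Fix $\epsilon=1/100$ and let $\delta$ be small. Whenever $l_-$ changes by $\epsilon/2$, the point $T_-w$ makes a full turn, so it meets a zero of $M$. At such a point $T$ is defined and $l_+=l_-+o(1)$.

Start at such a point with $|l_-|\le\epsilon$. Follow the crossing until $|\Delta l_-|=\epsilon$ or $|\Delta l_+|=2\epsilon$ for the first time. The map $T$ remains defined, and $|l_+|\le4\epsilon$.

- If we stop because $|\Delta l_+|=2\epsilon$, then $|\Delta l_-+\Delta l_+|\ge\epsilon$.
- If we stop because $|\Delta l_-|=\epsilon$, we have passed a zero of $M$ with $|\Delta l_-|\ge\epsilon/2$. There $|\Delta l_-+\Delta l_+|\ge\epsilon-o(1)$.

By (8), the image winds at least twice around $1$ inside the annulus $\big|\log|w-1|\big|\le4\epsilon$. Such a path contains crossings of both $Q_0$ and $Q_1$.

**Case 2: the axis is intact and the sphere is broken.** Let $T=T_-T_+^{-1}$. Choose disjoint closed arcs $J_0,J_1$ such that $M$ has opposite signs at the two ends of each. Choose a small $h>0$ with $|M|>3h$ at all four ends. Put
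$$Q_j=\{\theta\in J_j,\ h\le h_+\le2h\},$$
with the sides $h_+=h$ and $h_+=2h$ marked.

Since $a_+=a_-$, Lemma 7 shows that the image of a crossing lies in $\{0<h_-<3h\}$ and turns through an angle $(\log2+o(1))/\delta$. So it has a subpath on which $\theta$ runs through $J_j$ from end to end. Along this subpath, $h_+=h_-+M$ takes negative values and values above $2h$. This gives $(*)$, and proves part 1.

### 5.3. Homoclinic orbits

If the sphere is intact, the two-dimensional manifolds consist of heteroclinic orbits. If the axis is intact, the inner one-dimensional branches are heteroclinic and the outer ones leave $B_\mu$. In either case $B_\mu$ contains no orbit homoclinic to $S_\pm$.

Now let the unfolding be reversible, with both connections broken. The reversor acts on $\Sigma$ by complex conjugation, so $a_-=\bar a_+$ and $T_+\bar w=\overline{T_-w}$.

Put $q(\delta)=T_-a_+$. The number $a_+-a_-$ is purely imaginary and nonzero for all small $\delta$, so its argument is constant. By Lemma 7, the analytic function $\arg q(\delta)$ tends to $+\infty$ as $\delta\to0$. Hence $q(\delta)$ is real along a sequence of isolated values $\delta_n\to0$.

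At $\delta_n$ we have $T_-a_+=T_+a_-$, so an orbit runs from $S_+$ to $S_-$. A zero of $M$ gives an orbit from $S_-$ to $S_+$. This is a heteroclinic cycle.

For $\delta$ near $\delta_n$, put $b(\delta)=T_+^{-1}q(\delta)$. Then $b=a_-$ exactly when $q$ is real. So the analytic function $b-a_-$ has an isolated zero at $\delta_n$, and its argument has a limit as $\delta\downarrow\delta_n$. By Lemma 7, the point $T_-b(\delta)\in W^u(S_+)$ satisfies $h_-\to0$ and $\theta\to\infty$.

Since $M$ takes both signs at $\delta_n$, the value of $h_+=h_-+M$ at this point vanishes for infinitely many $\delta\to\delta_n$. At each such $\delta$ the point lies on $C_+\subset W^s(S_+)$, so its orbit is homoclinic. Shilnikov's condition holds because the real eigenvalue is $-2$ times the real part of the complex pair. ∎

## 6. Proof of Theorem D

In (M), put $\mu=c^2$, $z=\phi+\phi''$, $u=-(\phi''+i\phi')/2$ and $v=\bar u$. Then
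$$\dot u=iu-\tfrac12Q,\qquad\dot v=-iv-\tfrac12Q,\qquad\dot z=Q,\qquad Q=\mu-\tfrac12(u+v+z)^2.$$
This field is divergence-free. It is reversible after replacing $u$ by $iu$. Its coefficients lie in $\mathbb Z[i,\frac12]$, and
$$\alpha=-\tfrac12,\qquad\beta=-1,\qquad\gamma=1,\qquad H_3=\tfrac14.$$
So it is an unfolding, and (B1) holds at the prime $3$.

The curve $\Gamma$ is parametrized by $\phi$. The characteristic polynomial is $\lambda^3+\lambda+\phi$, which is irreducible over $\mathbb C(\phi)$. So (B2) holds, and Theorems B and C apply.

Finally, let $\phi$ be a homoclinic solution with limit $\phi_\infty$. Then $U(x,t)=\phi(x+\phi_\infty t)-\phi_\infty$ is a solitary wave of the Kuramoto–Sivashinsky equation, of amplitude $O(c)$. ∎
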